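\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\Jb}[1]{\langle #1\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title[Final velocities for the Schr\"odinger-Poisson system]{Final velocities, radial scattering and infinite fragmentation for the attractive Schr\"odinger-Poisson system}
\author{Claude}
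\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the attractive Schr\"odinger-Poisson system in three dimensions, with data of any size. We prove that the mass of every finite energy solution has a limiting distribution in the variable $x/t$. Every radial solution is the sum of a modified free wave and a part that stays at distance $O(t^{2/3})$ from the origin, and this exponent is optimal. Without symmetry no such decomposition holds. We construct regular, localized solutions whose limiting distribution has no atoms and puts almost all its mass on a set of Hausdorff dimension zero. They do not resolve into radiation and countably many localized pieces, whatever profiles are allowed. They come from a WKB approximation which is uniform on the whole half-line in time.
\end{abstract}
\maketitle

\section{Introduction}
Our subject is the large time behavior of the attractive Schr\"odinger-Poisson system
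\begin{equation}\label{eq:SP}
i\eps\partial_t u+\frac{\eps^2}{2}\Delta u=W[|u|^2]\,u,\qquad W[\rho]:=-\frac1{4\pi|x|}*\rho,\qquad x\in\R^3,
\end{equation}
also called the Schr\"odinger-Newton or gravitational Hartree equation. For each $\eps>0$ it is globally well posed in $H^1$. The mass $M=\|u\|_{L^2}^2$ is conserved, and the conservation of energy keeps $u$ bounded in $H^1$; see \cite{Caz}. If $u^\eps$ is a solution, then $u^\eps(t,\sqrt\eps x)$ is a solution for $\eps=1$. The semiclassical regime is therefore a large data regime for one fixed equation.

In that regime one looks for solutions close to $a_0e^{i\phi_0/\eps}$, where
\begin{equation}\label{eq:lim}
\left\{\begin{aligned}
&\partial_ta_0+\nabla\phi_0\cdot\nabla a_0+\tfrac12a_0\Delta\phi_0=0,\\
&\partial_t\phi_0+\tfrac12|\nabla\phi_0|^2+W[|a_0|^2]=0.
\end{aligned}\right.
\end{equation}
These are the pressureless Euler-Poisson equations. Alazard and Carles \cite{AC} justified the WKB approximation locally in time by the method of Grenier \cite{Gre}. Longer times require a solution of \eqref{eq:lim} without caustics. Starting from the critical thresholds of \cite{ELT}, Liu and Tadmor \cite{LT} treated such solutions in the one-dimensional repulsive case, and Masaki \cite{Ma} in the attractive case in dimensions three and higher. Masaki's flows are radial, and each shell moves exactly at its escape velocity, so that in $\R^3$ its radius grows like $t^{2/3}$. His approximation holds for $t\lesssim\log(1/\eps)$, and so it does not reach the limit $t\to\infty$ for any fixed solution.

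About that limit the following is known. Small localized solutions exhibit modified scattering \cite{HN,PX}, and modified wave operators exist for large asymptotic states \cite{GV}. There are multi-solitons that follow hyperbolic and parabolic Newtonian orbits \cite{KMR,Wu}. Xie \cite{Xie} recently proved modified scattering for all data of finite energy and variance in the repulsive case. Her large data result in the attractive case concerns radial solutions in an external repulsive Coulomb field, under a bound on the mass.

For general solutions of \eqref{eq:SP} the usual expectation is a resolution into radiation and solitons. A weaker expectation is a resolution into radiation and localized pieces of unspecified shape. For local nonlinearities, theorems of this weaker kind are proved in \cite{Tao1,Tao2,LS}, and a related conjecture is formulated in \cite{HJW}. Two features set \eqref{eq:SP} apart: the force has long range, and there are solitons of arbitrarily small mass. We show that every solution nevertheless has a final distribution of velocities. We then show that the weak resolution holds for radial solutions and fails in general.

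\subsection{Main result}
For a solution $u$ put
\[
\mu_t:=t^3|u(t,ty)|^2\,dy .
\]
We call $\mu$ the \emph{final velocity distribution} of $u$ if $\int\varphi\,d\mu_t\to\int\varphi\,d\mu$ as $t\to\infty$ for every bounded continuous $\varphi$. We write $\Sigma^s=\{f\in H^s:\Jb{x}^sf\in L^2\}$.

\begin{theorem}\label{thm:main}
Let $\eps=1$.
\begin{enumerate}
\item Every solution $u\in C([0,\infty);H^1)$ of \eqref{eq:SP} has a final velocity distribution $\mu$.
\item If $u$ is also radial, there is $u_+\in L^2$ such that
\[
\mu=|u_+|^2dy+(M-\|u_+\|_{L^2}^2)\,\delta_0 .
\]
With $W=W[|u|^2]$ and $\theta(t,y)=\int_1^tW(\tau,\tau y)\,d\tau$, one has
\begin{equation}\label{eq:dec}
u(t,x)=t^{-3/2}e^{i|x|^2/2t-i\theta(t,x/t)}u_+(x/t)+u_{\rm loc}(t,x),
\end{equation}
where, for all $\Lambda\ge6$,
\begin{equation}\label{eq:core}
\limsup_{t\to\infty}\int_{|x|\ge\Lambda t^{2/3}}|u_{\rm loc}(t,x)|^2dx\le C\Lambda^{-3}.
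\end{equation}
The exponent $2/3$ cannot be lowered.
\item Let $s\ge1$ be an integer and $\delta>0$. There is a nonzero solution $u\in C([0,\infty);\Sigma^s)$ with $\|u(t)\|_{L^\infty}\le C/(1+t)$ such that $\mu$ has no atoms and
\[
\mu(\Gamma)\ge(1-\delta)M
\]
for a compact set $\Gamma$ of Hausdorff dimension zero.
\end{enumerate}
\end{theorem}

\begin{remark}
Part (1) is the counterpart of the existence of asymptotic velocities for $N$ particles \cite{MS,De}, in a setting where the number of clusters is not bounded. It shows that solitons cannot wander. Indeed, suppose that a fixed positive mass stays within $o(t)$ of a continuous path $x(t)$. Then $x(t)/t$ is bounded, and its limit points form a connected subset of a finite set of atoms of $\mu$. Hence $x(t)/t$ converges.
\end{remark}

\begin{remark}
Part (2) needs neither weights nor smallness. By Newton's theorem, $\theta(t,y)/\log t\to W[\mu](y)$ for $y\ne0$.
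\end{remark}

\begin{remark}
In part (3), the absence of atoms means that the mass in any ball of radius $o(t)$ tends to zero, wherever the ball is placed. So the solution contains no localized piece. On the other hand, by restricting to small neighborhoods of $\Gamma$ one gets
\[
\liminf_{t\to\infty}\|u(t)-t^{-3/2}e^{iS(t,x)}f(x/t)\|_{L^2}^2\ge(1-\delta)M
\]
for every $f\in L^2$ and every real phase $S$. What happens is that the mass splits into clouds, each cloud splits again, and the process never stops. Solutions with anomalously slow decay and no solitons are known for the integrable cubic equation on the line \cite{BM}. We know of no earlier example with a singular continuous final velocity distribution.
\end{remark}

\begin{remark}
We do not describe $u_{\rm loc}$ below the scale $t^{2/3}$. For non-radial solutions, we also do not prove that the absolutely continuous part of $\mu$ always comes from a modified free wave.
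\end{remark}

Part (3) and the optimality in part (2) rest on two further theorems. The first provides caustic-free solutions of \eqref{eq:lim}, and the second is a WKB approximation around them. They start from the following geometric datum, in which $|\cdot|$ denotes volume.

\begin{assumption}\label{asmp}
Let $B_0$ be the closed unit ball and $\cB_0=\{B_0\}$. For each $k\ge1$, $\cB_k$ is a finite nonempty family of disjoint closed balls. Each of them lies in the interior of a ball of $\cB_{k-1}$, called its parent. We put $K=\bigcap_k\bigcup_{B\in\cB_k}B$.
\end{assumption}

\begin{theorem}\label{thm:global}
Suppose Assumption \ref{asmp} and let $\delta>0$. Then \eqref{eq:lim} has a smooth solution $(a_0,\phi_0)$ on $[1,\infty)\times\R^3$ such that $a_0(t)$ is a positive Schwartz function, $\|a_0\|_{L^2}^2\le|B_0|+\delta$, and $t^3a_0(t,ty)^2dy$ converges to a measure $\mu$ with the following properties.
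\begin{itemize}
\item There is a compact set $\Gamma$ of Hausdorff dimension zero such that $\mu(\Gamma)=|K|$ and $\mu$ is absolutely continuous outside $\Gamma$.
\item Every atom of $\mu$ has mass at most $\inf_k\max_{B\in\cB_k}|B|$.
\end{itemize}
If all the balls are centered at the origin, the solution is radial and $\Gamma=\{0\}$.
\end{theorem}

\begin{theorem}\label{thm:WKB}
Let $(a_0,\phi_0)$ be the solution constructed in Theorem \ref{thm:global}, and let $s\ge1$ be an integer. For all sufficiently small $\eps>0$, \eqref{eq:SP} has a solution $u^\eps\in C([1,\infty);\Sigma^s)$ such that, for all $t\ge1$,
\begin{gather}
\|e^{-i\phi_0(t)/\eps}u^\eps(t)-a_0(t)\|_{H^s}\le C\eps,\label{eq:WKB1}\\
\||u^\eps(t)|-a_0(t)\|_{L^2}\le C\eps^2t^{-3/5},\qquad\|u^\eps(t)\|_{L^\infty}\le Ct^{-1}.\label{eq:WKB2}
\end{gather}
The constant is independent of $t$ and $\eps$. If all the balls are centered at the origin, $u^\eps$ is radial.
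\end{theorem}

\begin{remark}
The time interval in \eqref{eq:WKB1} is infinite, whereas it is of length $\log(1/\eps)$ in \cite{Ma}. In exchange, the $O(\eps)$ correction of the initial amplitude is selected by our construction, while it can be prescribed in \cite{Ma}.
\end{remark}

To deduce Theorem \ref{thm:main} (3), use Vitali's covering theorem to choose families $\cB_k$ whose radii tend to zero and for which $|K|$ is as close to $|B_0|$ as we wish. By \eqref{eq:WKB2}, the final velocity distribution of $u^\eps$ is the measure of Theorem \ref{thm:global}. Fix $\eps$ and take $u(t,x)=u^\eps(1+t,\sqrt\eps x)$. Concentric balls with $|K|>0$ give instead a radial solution with $\mu(\{0\})>0$ and $|u|\le C/t$. Its mass in $|x|\le o(t^{2/3})$ tends to zero, which proves the optimality in part (2).

We indicate where the ideas come from. In part (1) the role of Graf's convex function \cite{Gra} is played by a sup-convolution \cite{LL} of a virial functional with respect to the velocity of the frame. The maximizing frame automatically avoids all clusters. Part (2) adapts the phase space analysis of linear scattering theory \cite{En,De,DG}, where the scale $t^{2/3}$ also appears. The flows of Theorem \ref{thm:global} are Newtonian ``Swiss cheese'' models \cite{ES} made of caustic-free radial flows like those of \cite{Ma}. Nested models of this type were used in general relativity in \cite{Ko}. We correct them by a Lagrangian expansion around dust, as is done for collapsing stars in \cite{GHJ}, and then solve backwards from infinity as in \cite{Me,KMR}.

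Sections \ref{sec:vel} and \ref{sec:rad} contain the proofs of parts (1) and (2) of Theorem \ref{thm:main}. Section \ref{sec:pre} prepares the radial building blocks. Section \ref{sec:global} glues them together and proves Theorem \ref{thm:global}. Theorem \ref{thm:WKB} is proved in Section \ref{sec:WKB}.

\section{Proof of Theorem \ref{thm:main} (1)}\label{sec:vel}
In this section and the next, $\eps=1$, $\rho=|u|^2$, $j=\Im(\bar u\nabla u)$ and $W=W[\rho]$. Constants may depend on $\sup_t\|u(t)\|_{H^1}$.

\smallbreak
{\bf Step 1}. Testing $\partial_t\rho+\dv j=0$ against a cutoff gives
\[
\int_{|x|\ge2\Lambda t}\rho(t)\le\int_{|x|\ge\Lambda t}\rho(0)+\frac C\Lambda .
\]
Hence the family $(\mu_t)_{t\ge1}$ is tight. A finite measure is determined by its one-dimensional marginals. By rotation invariance, it therefore suffices to show that all limit points of $\mu_t$ have the same marginal in $y_1$.

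\smallbreak
{\bf Step 2}. Fix a smooth even convex function $\beta$ with $\beta(q)=|q|$ for $|q|\ge1$. For $b\in\R$ and $t\ge1$ put
\[
\ell=t^{1/2},\qquad z=x_1-bt,\qquad q=z/\ell,\qquad\Psi_b(t,x)=\ell\beta(q).
\]
As $\rho$ need not have a first moment, we replace $\int\Psi_b\rho$ by
\[
P(t,b)=\int(\Psi_b-\Psi_0)\rho\,dx+\int_1^t\!\!\int(\rho\,\partial_t\Psi_0+j\cdot\nabla\Psi_0)\,dx\,d\tau .
\]
Then $|P(t,0)|\le Ct$, the function $P(t,\cdot)/t$ is $M$-Lipschitz, and
\[
\partial_tP=\int(\rho\,\partial_t\Psi_b+j\cdot\nabla\Psi_b)\,dx.
\]
The momentum equation
\[
\partial_tj+\dv\Re(\nabla u\otimes\nabla\bar u)-\tfrac14\nabla\Delta\rho=-\rho\nabla W
\]
shows that $P$ is $C^2$ in $t$, with
\begin{multline*}
\partial_t^2P=\int\frac{\beta''(q)}\ell\,\bigl|(-i\partial_1-b-q\dot\ell)u\bigr|^2dx\\
+\int\Bigl(\ddot\ell\,(\beta-q\beta')-\frac{\beta''''}{4\ell^3}\Bigr)\rho\,dx-I(t,b).
\end{multline*}
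Here, with $z'=x_1'-bt$,
\[
I(t,b)=\frac1{8\pi}\iint\frac{(\beta'(z/\ell)-\beta'(z'/\ell))(z-z')}{|x-x'|^3}\,\rho(x)\rho(x')\,dx\,dx' .
\]
As usual, the identity is first obtained for $H^2$ solutions and extends to $H^1$ by continuity. Since $\beta-q\beta'$ is bounded,
\begin{equation}\label{eq:vir}
\partial_t^2P(t,b)\ge-Ct^{-3/2}-I(t,b).
\end{equation}

\smallbreak
{\bf Step 3}. The term $I$ is the attraction across the plane $z=0$. It is not small if a cluster sits on that plane, so we let the solution choose the plane. For $a\in\R$ and $\delta\in(0,1)$ define
\begin{equation}\label{eq:G}
G(t)=\max_{b\in\R}\Bigl(P(t,b)-\frac{t(b-a)^2}{2\delta}\Bigr).
\end{equation}
The maximum is attained in $|b-a|\le2M\delta$. Hence $G$ is continuous, and
\begin{equation}\label{eq:GP}
0\le G(t)-P(t,a)\le M^2\delta t/2 .
\end{equation}

Fix $t$ and a maximizer $b$. Comparing $b$ with $b\pm2r/t$ gives
\[
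\int\ell\Bigl(\beta\bigl(\tfrac{z+2r}\ell\bigr)+\beta\bigl(\tfrac{z-2r}\ell\bigr)-2\beta\bigl(\tfrac z\ell\bigr)\Bigr)\rho\,dx\le\frac{4r^2}{\delta t}.
\]
The factor in front of $\rho$ is nonnegative. If $r\ge\ell$ and $|z|\le r$, it is at least $4r-2r$. Therefore
\begin{equation}\label{eq:slab}
M_r:=\int_{|z|\le r}\rho\,dx\le\frac{2r}{\delta t}\qquad\text{for all }r\ge\ell .
\end{equation}

We now estimate $I$ at this $b$. When $|z|,|z'|\le2\ell$, the kernel is at most $C\ell^{-1}|x-x'|^{-1}$. By the Cauchy-Schwarz and Hardy inequalities,
\begin{equation}\label{eq:Hardy}
\sup_x\int_{|z'|\le2\ell}\frac{\rho(x')}{|x-x'|}\,dx'\le2M_{2\ell}^{1/2}\|\nabla u\|_{L^2}.
\end{equation}
These pairs thus contribute at most $C\ell^{-1}M_{2\ell}^{3/2}\le C_\delta t^{-5/4}$.

For the other pairs we may assume $|z|\ge|z'|$ and $|z|>2\ell$. The kernel vanishes unless $z'\operatorname{sgn}z<\ell$, and in that case $|z-z'|\ge|z|/2$. It is therefore at most $8/z^2\le C(\ell+|z|)^{-1}(\ell+|z'|)^{-1}$. Summing \eqref{eq:slab} over dyadic $r$ between $\ell$ and $t$, we find
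\[
\int\frac{\rho}{\ell+|z|}\,dx\le C_\delta\frac{\log2t}t .
\]
These pairs contribute at most $C_\delta t^{-2}\log^22t$. By \eqref{eq:vir},
\begin{equation}\label{eq:atmax}
\partial_t^2P(t,b)\ge-C_\delta t^{-5/4}\quad\text{whenever $b$ is a maximizer at time $t$.}
\end{equation}

\smallbreak
{\bf Step 4}. Let $\widetilde G=G-C't^{3/4}$ with $\frac3{16}C'>C_\delta$. The penalty in \eqref{eq:G} is linear in $t$. Freezing the maximizer, we see from \eqref{eq:atmax} that at each $t_0>1$ the function $\widetilde G$ is touched from below by a $C^2$ function whose second derivative at $t_0$ is positive. So $\widetilde G$ minus an affine function never has an interior local maximum, which means that $\widetilde G$ is convex. Since $|\widetilde G|\le Ct$, the quotient $G(t)/t$ converges as $t\to\infty$.

As $\delta$ is arbitrary, \eqref{eq:GP} shows that $P(t,a)/t$ converges for each $a$. Now
\[
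\frac{P(t,a)-P(t,0)}t=\int(|y_1-a|-|y_1|)\,d\mu_t+O(t^{-1/2}).
\]
The function $a\mapsto\int(|y_1-a|-|y_1|)\,d\mu$ is thus the same for all limit points $\mu$. Its second derivative is twice the marginal of $\mu$ in $y_1$. \qed

\section{Proof of Theorem \ref{thm:main} (2)}\label{sec:rad}
Let $\psi(t,r)=\sqrt{4\pi}\,r\,u(t,|r|)$ for $r\in\R$, and $p=-i\partial_r$. Then $\psi$ is continuous with values in $H^1(\R)$ and solves $i\partial_t\psi=(\frac12p^2+W)\psi$. Newton's theorem gives $|\partial_rW|\le M/(4\pi r^2)$. For a time-dependent operator $\Theta$ we write
\[
D\Theta=\partial_t\Theta+i[\tfrac12p^2+W,\Theta],
\]
understood as a quadratic form on $H^1(\R)$.

\subsection{Two almost monotone observables}
Fix a smooth nondecreasing function $\Xi$, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$, such that $(\Xi\Xi')^{1/2}$ is smooth. For $0<v\le1$ and $T\ge v^{-3}$ put
\[
F=\Xi\Bigl(\frac p{2v}\Bigr)^2,\qquad f=\Xi\Bigl(\frac r{vt}\Bigr),\qquad\tilde f=\Xi\Bigl(\frac{r-4vt}{vT}\Bigr),
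\]
and $\Theta=fFf$, $\widetilde\Theta=\tilde f(1-F)\tilde f$.

\begin{lemma}\label{lem:obs}
For $t>0$, $D\Theta\ge-Cv^{-3}t^{-2}$ and $D\widetilde\Theta\le Cv^{-3}T^{-2}$.
\end{lemma}
\begin{proof}
Writing one factor as a Fourier integral gives the standard bound
\begin{equation}\label{eq:comm}
\|[g(r),G(p)]\|\le C\min\bigl(\|g'\|_{L^\infty}\|\widehat{G'}\|_{L^1},\ \|\widehat{g'}\|_{L^1}\|G'\|_{L^\infty}\bigr).
\end{equation}
Let $g_1,g_2,g_3$ be fixed smooth real functions with compactly supported derivatives and $g_1g_2=g_3^2$, evaluated at $(r-r_0)/L$. If $G\ge0$, comparing $g_1G(p)g_2$ with $g_3G(p)g_3$ gives
\begin{equation}\label{eq:Gard}
\Re\,g_1G(p)g_2\ge-C\|G'\|_{L^\infty}/L .
\end{equation}

Let $L=vt$. We have $D\The=2\Re(fF\,Df)+if[W,F]f$ for $\The=\Theta$, and
\[
Df=(p-2v)\,\partial_rf+(2v-r/t)\,\partial_rf+\tfrac i2\partial_r^2f .
\]
To the first term we apply \eqref{eq:Gard} with $G(\xi)=(\xi-2v)F(\xi)\ge0$, whose derivative is $O(1)$. To the second we apply it with $G=F$, whose derivative is $O(1/v)$. Here we use that $(2-r)\Xi\Xi'$ is the square of a smooth function. The third term is $O(L^{-2})$. Altogether $2\Re(fF\,Df)\ge-CL^{-2}$.

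In $f[W,F]f$ we may replace $W$ by $W(t,\max(r,L))$. By \eqref{eq:comm}, its norm is then at most $C/(vL^2)$. This proves the first inequality.

The second follows in the same way with $L=vT$. Now $D\tilde f=(p-4v)\partial_r\tilde f+O(L^{-2})$, and we take $G(\xi)=(4v-\xi)(1-F(\xi))\ge0$.
\end{proof}

\subsection{Proof of the decomposition}
{\bf Step 1}. We bound the exterior mass. Let $f_T=\tilde f(T,\cdot)$, which vanishes for $r\le5vT$ and equals $1$ for $r\ge6vT$. Integrating the second inequality of Lemma \ref{lem:obs} over $[0,T]$ gives
\begin{equation}\label{eq:in}
\|(1-F)^{1/2}f_T\psi(T)\|_{L^2}^2\le\int_{|x|\ge vT}\rho(0)+\frac C{v^3T}.
\end{equation}
Integrating the first over $[T,t]$ and letting $t\to\infty$, we get from part (1)
\[
\|F^{1/2}f\psi(T)\|_{L^2}^2\le\mu(\{|y|\ge v\})+\frac C{v^3T}.
\]
At time $T$ we have $f_T=f_Tf$, and $\|[f_T,F^{1/2}]\|\le C/(v^2T)$ by \eqref{eq:comm}. So the last bound also holds with $f_T$ in place of $f$. Adding \eqref{eq:in}, we obtain
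\begin{equation}\label{eq:ext}
\int_{|x|\ge6vT}\rho(T)\le\mu(\R^3\setminus\{0\})+\int_{|x|\ge vT}\rho(0)+\frac C{v^3T}.
\end{equation}

\smallbreak
{\bf Step 2}. Fix $v$ and let $W_v(t,r)=W(t,\max(r,vt))$. This potential is bounded, and $|\partial_rW_v|\le C_vt^{-2}$. Let $\cU(t)$ be the propagator of $\frac12p^2+W_v$ on $L^2(\R)$ from time $1$. Let $\varphi(t)=\cU(t)\varphi_1$ with $\varphi_1\in H^1(\R)$.

By Lemma \ref{lem:obs}, the form $E(t)=D\Theta+C_vt^{-2}$ is nonnegative. It is unchanged if $W$ is replaced by $W_v$, because the two agree on the support of $f$. Since $0\le\Theta\le1$,
\[
\int_1^\infty\Jb{E\psi,\psi}\,dt<\infty,\qquad\int_1^\infty\Jb{E\varphi,\varphi}\,dt\le C_v\|\varphi_1\|_{L^2}^2 .
\]
Moreover $\frac d{dt}\Jb{\Theta\psi,\varphi}=\Jb{(D\Theta)\psi,\varphi}$. The Cauchy-Schwarz inequality for $E$ then shows that $\Jb{\Theta\psi,\varphi}$ converges, uniformly for $\|\varphi_1\|_{L^2}\le1$. Hence $\cU(t)^{-1}\Theta\psi(t)$ has a limit $\psi_v$ in $L^2$.

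By \eqref{eq:in} and \eqref{eq:comm}, $f_T(1-\Theta(T))\psi(T)\to0$ in $L^2$ as $T\to\infty$. Consequently
\begin{equation}\label{eq:cmp}
\|\psi(t)-\cU(t)\psi_v\|_{L^2(r\ge6vt)}\to0 .
\end{equation}

\smallbreak
{\bf Step 3}. For $\varphi=\cU(t)\varphi_1$ with $\varphi_1\in L^2$, set
\[
g(t,y)=t^{1/2}e^{-ity^2/2}\varphi(t,ty),\qquad\theta_v(t,y)=\int_1^tW_v(\tau,\tau y)\,d\tau .
\]
Then $i\partial_tg+\frac1{2t^2}\partial_y^2g=W_v(t,ty)g$, and the $y$-derivative of this potential is $O(1/t)$.

If $g(1)\in H^1$, it follows that $\|\partial_yg\|_{L^2}+\|\partial_y\theta_v\|_{L^\infty}\le C\log2t$. Thus $e^{i\theta_v}g$ is $O(\log2t)$ in $H^1$, and its time derivative is $O(t^{-2}\log^22t)$ in $H^{-1}$. By interpolation, its oscillation in $L^2$ over $[t,2t]$ is $O(t^{-1/2}\log^{3/2}2t)$. So it converges in $L^2$. By density and unitarity, the convergence holds for every $\varphi_1\in L^2$.

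\smallbreak
{\bf Step 4}. We have $\theta_v=\theta$ for $y\ge v$. By \eqref{eq:cmp} and Step 3,
\[
t^{3/2}e^{-it|y|^2/2+i\theta(t,y)}u(t,ty)
\]
converges in $L^2(|y|\ge6v)$ for every $v\in(0,1]$. The limit defines $u_+\in L^2(\R^3)$, and $\mu=|u_+|^2dy$ outside the origin.

Define $u_{\rm loc}$ by \eqref{eq:dec}, and let $\delta>0$. The mass of $u_{\rm loc}$ in $|x|\ge\delta t$ tends to zero. Now apply \eqref{eq:ext} with $T=t$ and $6v=\Lambda t^{-1/3}$. It shows that the mass of $u$ in $\Lambda t^{2/3}\le|x|\le\delta t$ is at most
\[
\|u_+\|_{L^2(|y|\le\delta)}^2+C\Lambda^{-3}+o(1).
\]
In the same region the first term of \eqref{eq:dec} has mass at most $\|u_+\|^2_{L^2(|y|\le\delta)}$. Letting $t\to\infty$ and then $\delta\to0$ proves \eqref{eq:core}. \qed

\section{Preliminaries for the proof of Theorems \ref{thm:global} and \ref{thm:WKB}}\label{sec:pre}
We look for a positive amplitude $A$ and a gradient field $V$ such that
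\begin{equation}\label{eq:Mad}
\left\{\begin{aligned}
&\partial_tA+V\cdot\nabla A+\tfrac12A\dv V=0,\\
&\partial_tV+V\cdot\nabla V+\nabla W[A^2]-h\nabla Q=\cR,\qquad Q:=\frac{\Delta A}{2A},
\end{aligned}\right.
\end{equation}
with a small residual $\cR$. For $h=\eps^2$ and $\cR=0$ this is the Madelung form of \eqref{eq:SP}. In this section everything is radial, and $\nabla W[A^2]$ means $|x|^{-3}x\int_0^{|x|}A^2r^2dr$, also when the mass is infinite.

\subsection{Homogeneous flows}
For $c\ge0$, let $R(t,c)$ be the increasing solution of
\[
\dot R^2=c+\frac2{3R},\qquad R(0,c)=0 .
\]
Then $\ddot R=-1/(3R^2)$. So $(A,V)=(R^{-3/2},\dot Rx/R)$ solves \eqref{eq:Mad} with $\cR=0$ for every $h$. We call it the \emph{homogeneous flow of energy $c$}. Note that $R/t\to\sqrt c$.

By scaling, $R(t,c)=t^{2/3}g(ct^{2/3})$, where
\[
\int_0^{g(q)}\Bigl(q+\frac2{3x}\Bigr)^{-1/2}dx=1.
\]
The implicit function theorem shows that $g$ is smooth on $[0,\infty)$, with $g>0$ and $g'>0$. As $q\to\infty$ we have $g\sim\sqrt q$, and the equation for $R$ reads $qg'=\frac32(q+\frac2{3g})^{1/2}-g$. This identity and its derivatives give
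\begin{equation}\label{eq:g}
g\simeq(1+q)^{1/2},\qquad g'\simeq(1+q)^{-1/2},\qquad|g^{(j)}|\le C_j(1+q)^{1/2-j}.
\end{equation}

\subsection{Two radial flows}
Let $z\in\R^3$ be a Lagrangian label carrying the mass $e^{-2\sigma(z)}dz$. We use smooth radial nondecreasing functions $\sigma(z)$ and $c(z)$ of two kinds.
\begin{itemize}
\item \emph{Outer case}: $\sigma=0$ and $c=1$ for $|z|\le1$. For $|z|\ge2$, $\sigma$ is a positive multiple of $|z|^{1/2}$ and $c=|z|^2$.
\item \emph{Inner case}: $\sigma=0$ and $c=c_-+(c_+-c_-)\vartheta(|z|)$, where $0<c_-\le c_+\le1$. The function $\vartheta$ vanishes on $[0,\varrho]$ for some $\varrho\in(0,1)$, equals $e^{-1/(r-\varrho)}$ just to the right of $\varrho$, and equals $1$ on $[1,\infty)$.
\end{itemize}
Constants may depend on $\vartheta$ and on the outer data, but never on $c_\pm$. Put
\[
m(z)=|z|^{-3}\int_0^{|z|}e^{-2\sigma}r^2dr,\qquad\chi_0(t,z)=(3m)^{1/3}R(t,c(z))=:t^{2/3}e^{\lambda(t,z)}.
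\]
Then $\ddot\chi_0=-m/\chi_0^2$, which is Newton's law for the map $z\mapsto\chi_0z$. In the inner case $m=1/3$. In the outer case $m$ is an elliptic symbol of order $-3$.

Let $S^\gamma$ be the Fr\'echet space of smooth functions on $[1,\infty)\times\R^3$ such that
\[
|(t\partial_t)^j\partial_z^\alpha f|\le C_{j,\alpha,\eta}\,t^{\gamma+\eta}\Jb{z}^{-|\alpha|}\qquad\text{for all }j,\ \alpha\text{ and all }\eta>0 .
\]
We have $S^\gamma S^{\gamma'}\subset S^{\gamma+\gamma'}$. If $f\in S^0$ is bounded below, then $e^{-f}\in S^0$. If its lower bound is positive, then $1/f$ and $\log f$ belong to $S^0$.

\begin{lemma}\label{lem:flow}
In both cases $\lambda\in S^0$. With $\kappa=t\dot\chi_0/\chi_0$ and $d=1+z\cdot\nabla\lambda$,
\begin{equation}\label{eq:flow}
C^{-1}t^{2/3}\le\chi_0\le Ct,\quad\tfrac23\le\kappa\le C,\quad d\ge C^{-1},\quad|t\partial_td|\le Cd .
\end{equation}
In the inner case this constant is independent of $\vartheta$, and $\lambda\to\log g(0)$ in $S^0$ as $c_+\to0$, uniformly in $c_-$.
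\end{lemma}
\begin{proof}
With $q=ct^{2/3}$ we have $\lambda=\frac13\log(3m)+\log g(q)$ and
\[
\kappa=\frac23\Bigl(1+\frac{qg'}g\Bigr),\qquad d=\frac{e^{-2\sigma}}{3m}+\frac{g'(q)}{g(q)}\,t^{2/3}z\cdot\nabla c .
\]
Both terms of $d$ are nonnegative. In the inner case the first is $1$. In the outer case the first is bounded below on $|z|\le2$, and the second equals $2qg'/g\simeq1$ on $|z|\ge2$. Thus \eqref{eq:flow} follows from \eqref{eq:g}.

In the outer case, \eqref{eq:g} also shows that $\lambda-\frac13\log t$ satisfies the estimates of $S^0$ with $\eta=0$.

In the inner case, $|\vartheta^{(j)}|\le C_{j,\eta}\vartheta^{1-\eta}$ for all $\eta\in(0,1)$. Hence
\[
|(t\partial_t)^j\partial_z^\alpha q|\le Cq^{1-\eta}(c_+t)^\eta\le C(1+q)(c_+t)^\eta .
\]
Since $|\partial_q^l\log g|\le C_l(1+q)^{-l}$ for $l\ge1$, the function $\lambda-\log g(0)$ and all its derivatives in $t\partial_t$ and $\partial_z$ are $O((c_+t)^\eta)$ for every small $\eta>0$. Its $z$-derivatives vanish for $|z|\ge1$.
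\end{proof}

\subsection{The linearized equation}
Perturbations of these flows can grow in time, which is the Jeans instability. The next lemma selects decaying ones. Let
\[
\cL\zeta=\frac{\chi_0^2}m\,\partial_t^2(\chi_0\zeta)-2\zeta .
\]

\begin{lemma}\label{lem:lin}
If $\gamma<0$ and $\gamma\ne-1$, then $\cL$ has a continuous linear right inverse $S^\gamma\to mS^\gamma$. It acts separately for each $z$, and it preserves radial symmetry.
\end{lemma}
\begin{proof}
The function $\dot\chi_0$ solves the linearization of Newton's law. If $\chi_0\zeta=\dot\chi_0Y$, that is, $\zeta=\kappa Y/t$, the equation $\cL\zeta=f$ therefore becomes
\[
\partial_t(\dot\chi_0^2\dot Y)=m\dot\chi_0\chi_0^{-2}f.
\]
We take
\[
\dot Y(t,z)=-m\int_1^\infty k(t,\tau,z)f(\tau t,z)\,d\tau,\qquad k=\frac{t\,\dot\chi_0(\tau t,z)}{\dot\chi_0(t,z)^2\chi_0(\tau t,z)^2}.
\]
The kernel is positive, and $\int_1^\infty k\,d\tau=(\dot\chi_0^2\chi_0)^{-1}=\kappa^{-2}e^{-3\lambda}\le C$.

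Moreover, $\log k$ is a linear combination of $\log\tau$ and of the values of $\lambda,\log\kappa\in S^0$ at the times $t$ and $\tau t$. Hence
\[
|(t\partial_t)^j\partial_z^\alpha k|\le C(\tau t)^\eta\Jb{z}^{-|\alpha|}k.
\]
As $\gamma<0$, this gives $\dot Y\in mS^\gamma$. Let $Y=\int_1^t\dot Y$ if $\gamma>-1$, and $Y=-\int_t^\infty\dot Y$ if $\gamma<-1$. Then $Y\in mS^{\gamma+1}$, and so $\zeta\in mS^\gamma$.
\end{proof}

\subsection{Quantum corrections}
From now on $\omega=\Jb{x/t}$.

\begin{proposition}\label{prop:piece}
Let $N\ge1$. In both cases there is, for $0\le h\le h_N$, a smooth radial solution $(A,V,\cR)$ of \eqref{eq:Mad}. For $h=0$ it is the flow $z\mapsto\chi_0z$. It satisfies
\begin{align}
A+|\nabla V|&\le Ct^{-1},\label{eq:E1}\\
|\nabla^j\log A|+t|\nabla^{j+1}V|&\le(C_j+hC_{j,N})t^{-3j/5}&&(j\ge1),\label{eq:E2}\\
|\nabla^j\partial_h\log A|+\omega^2|\nabla^j\partial_hV|&\le C_{j,N}t^{-3/5}&&(j\ge0),\label{eq:E3}\\
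\omega^2|\nabla^j\cR|&\le C_{j,N}(ht^{-3/5})^{N+1}&&(j\ge0).\label{eq:E4}
\end{align}

In the outer case, $\omega^lA\le C_l/t$ for every $l$. On $|x|\le R(t,1)$ the solution is the homogeneous flow of energy $1$.

In the inner case, it is the homogeneous flow of energy $c_-$ on $|x|\le\varrho R(t,c_-)$, and that of energy $c_+$ on $|x|\ge R(t,c_+)$. Its mass in $|x|\le R(t,c_+)$ is $|B_0|$, and the constant in \eqref{eq:E1} is absolute. As $c_+\to0$ we may take $h_N\to\infty$ and $C_j,C_{j,N}\to0$, uniformly in $c_-$.
\end{proposition}
\begin{proof}
{\bf Step 1}. Put
\[
\chi=\chi_0(1+\zeta),\qquad\zeta=\sum_{l=1}^Nh^l\zeta_l,
\]
with radial functions $\zeta_l\in mS^{-2l/3}$ to be chosen. For small $h$, the functions $\zeta$, $z\cdot\nabla\zeta$ and their $t\partial_t$-derivatives are uniformly small. Then $\chi$ and $d_\chi=1+z\cdot\nabla\log\chi$ satisfy the bounds \eqref{eq:flow}, with other positive constants. So $x=\chi z$ is a diffeomorphism of $\R^3$ with Jacobian $\chi^3d_\chi$. Define
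\[
A(t,\chi z)=e^{-\sigma}(\chi^3d_\chi)^{-1/2},\qquad V(t,\chi z)=\dot\chi z .
\]
The first equation of \eqref{eq:Mad} holds, and $\nabla W[A^2]=mz/\chi^2$. The eigenvalues of the symmetric matrix $\nabla V$ are $\partial_t\log\chi$ and $\partial_t\log(\chi d_\chi)$. This proves \eqref{eq:E1}. In the outer case $\omega\simeq\Jb{z}$, which gives $\omega^lA\le C_l/t$.

\smallbreak
{\bf Step 2}. We view Eulerian quantities as functions of $(t,z)$. The operator
\[
\nabla_x=\chi^{-1}\Bigl(\nabla_z-\frac{\nabla_z\log\chi}{d_\chi}\,z\cdot\nabla_z\Bigr)
\]
maps $\chi_0^{-j}\Jb{z}^lS^\gamma$ into $\chi_0^{-j-1}\Jb{z}^{l-1}S^\gamma$. Therefore
\begin{equation}\label{eq:sym}
\nabla_x^j\log A\in\chi_0^{-j}\Jb{z}^{1/2-j}S^0,\qquad\nabla_x^{j+1}V\in t^{-1}\chi_0^{-j}\Jb{z}^{-j}S^0 .
\end{equation}
Since $2Q=\Delta\log A+|\nabla\log A|^2$, the smooth radial field $\nabla_xQ$ lies in $\chi_0^{-3}\Jb{z}^{-2}S^0$. It can thus be written as
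\[
\nabla_xQ=m\chi_0^{-2}P[\zeta]\,z,\qquad P[\zeta]\in\chi_0^{-1}S^0\subset S^{-2/3}.
\]
The residual is
\begin{equation}\label{eq:res}
\cR=\frac{mz}{\chi_0^2}\Bigl(\cL\zeta+\bigl[(1+\zeta)^{-2}-1+2\zeta-hP[\zeta]\bigr]\Bigr).
\end{equation}
We have $\partial_h^l\zeta\in S^{-2l/3}$. By the chain rule, the $l$-th $h$-derivative of the square bracket is bounded in $S^{-2l/3}$. At $h=0$ this derivative depends only on $\zeta_1,\dots,\zeta_{l-1}$.

Since $2l/3\ne1$, Lemma \ref{lem:lin} determines $\zeta_1,\dots,\zeta_N$ successively so that the Taylor coefficients of \eqref{eq:res} vanish up to order $N$. By Taylor's formula, the large parenthesis is then $O(h^{N+1})$ in $S^{-2(N+1)/3}$.

\smallbreak
{\bf Step 3}. Consider the region $|z|\le1$ in the outer case, and the regions $|z|\le\varrho$ and $|z|\ge1$ in the inner case. There $\sigma=0$ and $\chi_0$ does not depend on $z$, so that $P[0]=0$. By induction every $\zeta_l$ vanishes there, and so does $\cR$. This proves the statements on homogeneity and mass. In the inner case it also confines \eqref{eq:E2}--\eqref{eq:E4} to $|z|\le1$, where $\omega$ is bounded.

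As $3/5<2/3$, the estimate \eqref{eq:E2} follows from \eqref{eq:sym} and its $h$-derivative at fixed $z$. Likewise \eqref{eq:E4} follows from Step 2. For \eqref{eq:E3} we use
\[
\partial_h|_x=\partial_h|_z-\chi_0(\partial_h\zeta)\,z\cdot\nabla_x,\qquad\partial_h\zeta\in mS^{-2/3}.
\]
Together with \eqref{eq:sym} and $\chi_0\le Ct$, this gives $\partial_h\log A\in S^{-2/3}$ and $\partial_hV\in\Jb{z}^{-2}S^{-2/3}$.

Finally, let $c_+\to0$ in the inner case. The expression $P$ and the left sides of \eqref{eq:E2}--\eqref{eq:E4} vanish when $\lambda$ is constant and $\zeta=0$. Accordingly, every term estimated above contains a derivative of $\lambda$, or some $\zeta_l$ or a derivative of it, and the remaining factors are uniformly bounded in their symbol classes. By Lemmas \ref{lem:flow} and \ref{lem:lin} and induction, $\zeta_l\to0$ in $S^{-2l/3}$. The last assertion follows.
\end{proof}

\section{Proof of Theorem \ref{thm:global}}\label{sec:global}
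We carry the parameter $h$ through the construction, since it is needed in Section \ref{sec:WKB}.

\subsection{Replacing a ball}
Let $(A,V,\cR)$ solve \eqref{eq:Mad} with finite mass, and let $R_+=R(t,c_+)$. Suppose that, in a neighborhood of the moving ball $|x-\xi(t)|\le rR_+$,
\begin{equation}\label{eq:hom}
A=R_+^{-3/2},\qquad V=\dot\xi+\frac{\dot R_+}{R_+}(x-\xi),\qquad\cR=0 .
\end{equation}
Let $(A_*,V_*,\cR_*)$ be the inner solution of Proposition \ref{prop:piece} with parameter $hr^{-4}$. Inside the ball, replace $(A,V,\cR)$ by
\begin{equation}\label{eq:repl}
(A_*,\ \dot\xi+rV_*,\ r\cR_*)\qquad\text{evaluated at }\bigl(t,(x-\xi)/r\bigr).
\end{equation}

The new triple is smooth and again solves \eqref{eq:Mad}. Indeed, \eqref{eq:Mad} and \eqref{eq:hom} force the old field $\nabla W[A^2]$ to equal $-\ddot\xi+(x-\xi)/(3R_+^3)$ in the ball. The change of density is radial about $\xi$ and has zero integral. By Newton's theorem the field is unchanged outside the ball. Inside, it becomes $-\ddot\xi$ plus the radial field of the new density. This is exactly the field that \eqref{eq:repl} requires. The change of $V$ is a radial field, and so $V$ remains a gradient.

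\subsection{Iteration}
Let $y_B$ and $r_B$ be the center and radius of $B$. For $B\ne B_0$, choose $\varrho_B<1$ such that the children of $B$ lie in $|y-y_B|<\varrho_Br_B$, and fix a corresponding function $\vartheta_B$. Given $1=c_0>c_1>\dots>0$, define
\[
\xi_{B_0}=0,\qquad\xi_B(t)=\xi_{B'}(t)+R(t,c_{k-1})(y_B-y_{B'})
\]
for $B\in\cB_k$ with parent $B'$.

At stage $0$ we take the outer solution, with $\sigma$ chosen so that $\int_{|z|>1}e^{-2\sigma}\le\delta$. At stage $k\ge1$ we perform the replacement for every $B\in\cB_k$, with
\[
\xi=\xi_B,\quad r=r_B,\quad\vartheta=\vartheta_B,\quad c_+=c_{k-1},\quad c_-=c_k .
\]
These moving balls are disjoint. They lie in the homogeneous cores of their parents, so that \eqref{eq:hom} holds.

The changes of $\log A$, $V$ and $\cR$ caused by one ball are supported in $|x|\le R(t,1)$. They obey \eqref{eq:E2}--\eqref{eq:E4}, with constants multiplied by powers of $r_B$. By the last assertion of Proposition \ref{prop:piece}, we can choose $c_k\le c_{k-1}/2$ inductively so that the following holds, whatever $c_{k+1}\le c_k$ will be:
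\begin{itemize}
\item the replacements of stage $k+1$ are defined for $h\le1$ and $N\le k$;
\item for $j,N\le k$, their constants $C_j$ and $C_{j,N}$ add up to at most $2^{-k}$;
\item $c_k^{1/k}\,\#\cB_{k+1}\le1$.
\end{itemize}

Fix $N$ and take $h$ small enough for the first $N$ stages. The stages then converge with all their $x$-derivatives, uniformly on bounded time intervals. At each stage and at each point, $A$ and $\nabla V$ are those of a single building block. Hence \eqref{eq:E1} holds with a constant independent of the stage. We have proved the following.

\begin{proposition}\label{prop:app}
For each $N$ and $0\le h\le h_N$ there is a solution $(A,V,\cR)$ of \eqref{eq:Mad} on $[1,\infty)\times\R^3$, with $A>0$ and $V$ a gradient. It satisfies \eqref{eq:E1}--\eqref{eq:E4}, $\omega^lA\le C_l/t$ for all $l$, and $|V|\le C\omega$. For $h=0$ it is independent of $N$, and $\cR=0$.
\end{proposition}

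Take $h=0$ and let $a_0=A$. Let $\phi_0$ be a potential of $V$, with the additive function of time chosen so that \eqref{eq:lim} holds. Smoothness in time follows from the equations. The replacements preserve the mass, so $\|a_0\|_{L^2}^2\le|B_0|+\delta$.

\subsection{The final velocity distribution}
Let $\mu_t^k$ and $\mu_t$ be the measures $t^3A(t,ty)^2dy$ for $h=0$, at stage $k$ and in the limit respectively.

For each building block, $\chi_0z/t\to(3m)^{1/3}\sqrt c\,z$. This limit is a diffeomorphism, because $c$ is positive and nondecreasing and $(3m)^{1/3}|z|$ has positive derivative. Also $\xi_B(t)/t$ has a limit $v_B$. Hence $\mu_t^k$ converges to an absolutely continuous measure $\mu^k$.

For $B\in\cB_{k+1}$ let $\widehat B$ be the closed ball with center $v_B$ and radius $\sqrt{c_k}\,r_B$. These balls are disjoint, they are nested like the balls $B$, and $\mu^k(\widehat B)=|B|$.

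The stages after the $k$-th only rearrange mass inside each of the balls $|x-\xi_B|\le r_BR(t,c_k)$, $B\in\cB_{k+1}$. For bounded Lipschitz $\varphi$ and $l>k$, we deduce
\[
\Bigl|\int\varphi\,d(\mu_t-\mu_t^k)\Bigr|+\Bigl|\int\varphi\,d(\mu_t^l-\mu_t^k)\Bigr|\le C_\varphi\frac{R(t,c_k)}t\xrightarrow[t\to\infty]{}C_\varphi\sqrt{c_k}.
\]
So $\mu^k$ converges to a measure $\mu$, and $\mu_t\to\mu$. For the same reason, $\mu=\mu^k$ outside $\bigcup_{B\in\cB_{k+1}}\widehat B$, and $\mu(\widehat B)=|B|$.

Let $\Gamma=\bigcap_{k\ge1}\bigcup_{B\in\cB_k}\widehat B$. Then $\mu$ is absolutely continuous outside $\Gamma$, and
\[
\mu(\Gamma)=\lim_{k\to\infty}\sum_{B\in\cB_k}|B|=|K|.
\]
Every point of $\Gamma$ lies in one ball $\widehat B$ of each generation, which gives the bound on the atoms. For every $\gamma>0$,
\[
\#\cB_{k+1}\,c_k^{\gamma/2}\le c_k^{\gamma/2-1/k}\to0,
\]
so $\Gamma$ has Hausdorff dimension zero. If the balls are concentric, all $\xi_B$ vanish, the solution is radial, and $\Gamma=\{0\}$. \qed

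\section{Proof of Theorem \ref{thm:WKB}}\label{sec:WKB}
Let $n=s+2$, and let $(A,V,\cR)$ be given by Proposition \ref{prop:app} with $h=\eps^2$. For $0\le j\le n+1$ we have
\begin{equation}\label{eq:coef}
\omega^n|\nabla^jA|+|\nabla^{j+1}V|+|\nabla^jQ|\le Ct^{-1-j/2},\qquad|V|\le C\omega .
\end{equation}
The constant is independent of $N$, provided $\eps$ is small depending on $N$.

Following \cite{Gre}, we seek $u^\eps=ae^{i\phi/\eps}$ with a complex amplitude $a$. With $v=\nabla\phi$, it suffices to solve
\begin{equation}\label{eq:Gre}
\left\{\begin{aligned}
&\partial_ta+v\cdot\nabla a+\tfrac12a\dv v=\tfrac{i\eps}2\Delta a-i\eps Qa,\\
&\partial_t\phi+\tfrac12|v|^2+W[|a|^2]=\eps^2Q .
\end{aligned}\right.
\end{equation}
Write $a=A+\alpha$, $v=V+w$, $\nu=|a|^2-A^2$ and $E=\nabla W[\nu]$. Then
\begin{equation}\label{eq:dif}
\left\{\begin{aligned}
&\bigl(\partial_t+v\cdot\nabla+\tfrac12\dv v-\tfrac{i\eps}2\Delta+i\eps Q\bigr)\alpha=-w\cdot\nabla A-\tfrac12A\dv w,\\
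&\partial_tw+v\cdot\nabla w+w\cdot\nabla V+E=-\cR .
\end{aligned}\right.
\end{equation}

\subsection{The energy estimate}
We measure derivatives at the length scale $t^{1/2}$. Put $|f|_k=\sum_{j\le k}t^{j/2}\|\nabla^jf\|_{L^2}$ and
\[
\cN=|\alpha|_n+\|\omega^n\alpha\|_{L^2}+t^{-1/2}|w|_{n+1}+t^{1/2}\|E\|_{L^2}.
\]
The last term is treated as an independent unknown. This is what keeps the growth polynomial in spite of the long range of the force.

\begin{lemma}\label{lem:en}
There is $C_*$, independent of $N$ and $\eps$, with the following property. Let $(\alpha,w)$ be a smooth solution of \eqref{eq:dif}, with $\alpha$ in the Schwartz class and $w\in H^\infty$. As long as $\cN\le t^{-1/4}$,
\[
|\dot\cN|\le C_*t^{-1}\cN+t^{-1/2}|\cR|_{n+1}.
\]
\end{lemma}
\begin{proof}
Derivatives of the powers of $t$ contribute $O(\cN/t)$. The Sobolev inequality $\|f\|_{L^\infty}\le Ct^{-3/4}|f|_2$ and the hypothesis give
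\begin{equation}\label{eq:boot}
|\alpha|+t^{1/2}|\nabla\alpha|+t^{-1/2}|w|+|\nabla w|\le C/t .
\end{equation}

{\bf Step 1}. The operators $v\cdot\nabla+\frac12\dv v$, $i\Delta$ and $iQ$ are skew-symmetric. Apply $t^{j/2}\nabla^j$ to \eqref{eq:dif}. The terms involving $V$, $Q$ and $A$ are estimated by the Leibniz rule and \eqref{eq:coef}. The quadratic terms are estimated by \eqref{eq:boot} and the Moser inequalities
\begin{align*}
\|\nabla^j(fg)\|_{L^2}&\le C\bigl(\|f\|_{L^\infty}\|\nabla^jg\|_{L^2}+\|g\|_{L^\infty}\|\nabla^jf\|_{L^2}\bigr),\\
\|[\nabla^j,w\cdot\nabla]f\|_{L^2}&\le C\bigl(\|\nabla w\|_{L^\infty}\|\nabla^jf\|_{L^2}+\|\nabla f\|_{L^\infty}\|\nabla^jw\|_{L^2}\bigr).
\end{align*}
The result is
\begin{align*}
\Bigl|\frac d{dt}|\alpha|_n\Bigr|&\le Ct^{-1}|\alpha|_n+Ct^{-3/2}|w|_{n+1},\\
\Bigl|\frac d{dt}|w|_{n+1}\Bigr|&\le Ct^{-1}|w|_{n+1}+|E|_{n+1}+|\cR|_{n+1}.
\end{align*}
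Since $E$ is a gradient and $\dv E=\nu=2A\Re\alpha+|\alpha|^2$,
\[
t^{-1/2}|E|_{n+1}\le t^{-1/2}\|E\|_{L^2}+C|\nu|_n\le C\cN/t .
\]

{\bf Step 2}. The equations for $a$ and $A$ imply
\[
\partial_t\nu+\dv\bigl(\nu V+|a|^2w+\eps\Im(\bar a\nabla\alpha+\bar\alpha\nabla A)\bigr)=0 .
\]
Consequently
\[
\frac12\frac d{dt}\|E\|_{L^2}^2=-\int E\cdot\bigl(\nu V+|a|^2w+\eps\Im(\bar a\nabla\alpha+\bar\alpha\nabla A)\bigr)dx .
\]
Now $\nu E=\dv(E\otimes E-\frac12|E|^2\mathrm{Id})$. So the first term is at most $C\|\nabla V\|_{L^\infty}\|E\|_{L^2}^2$. With \eqref{eq:coef} and \eqref{eq:boot} we get
\[
\Bigl|\frac d{dt}\|E\|_{L^2}\Bigr|\le C\bigl(t^{-1}\|E\|_{L^2}+t^{-2}\|w\|_{L^2}+t^{-3/2}|\alpha|_1\bigr)\le Ct^{-3/2}\cN .
\]

{\bf Step 3}. We have $|\nabla\omega|\le1/t$ and $|(\partial_t+v\cdot\nabla)\omega|\le C\omega/t$. The weighted $L^2$ estimate for the first equation of \eqref{eq:dif} is therefore
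\[
\Bigl|\frac d{dt}\|\omega^n\alpha\|_{L^2}\Bigr|\le\frac Ct\bigl(\|\omega^n\alpha\|_{L^2}+\|\omega^{n-1}\nabla\alpha\|_{L^2}+t^{-1/2}|w|_1\bigr).
\]
Let $I_j=\|\omega^{n-j}\nabla^j\alpha\|_{L^2}$. Integration by parts gives $I_j^2\le CI_{j-1}(I_j+I_{j+1})$ for $0<j<n$. Hence
\begin{equation}\label{eq:interp}
I_j\le C(I_0+I_n)\le C\cN,
\end{equation}
which completes the proof.
\end{proof}

\subsection{Construction of the solution}
By \eqref{eq:E4} and $\|\omega^{-2}\|_{L^2}=Ct^{3/2}$,
\[
t^{-1/2}|\cR|_{n+1}\le C_N\,\eps^{2}\,t^{(n+3)/2-3(N+1)/5}.
\]
We now fix $N$ so large that the exponent of $t$ is at most $-C_*-3$.

In the unknowns $(\alpha,w,\nabla w)$, the system \eqref{eq:dif} consists of transport equations, the skew-symmetric term $\frac{i\eps}2\Delta$, and terms of order zero. The usual iteration scheme gives unique local solutions in the class of Lemma \ref{lem:en}. They persist as long as $\cN$ is bounded; see \cite{Gre}, and \cite{AC} for the Poisson coupling with a linearly growing velocity.

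For $T>1$, solve \eqref{eq:dif} backwards from $(\alpha,w)(T)=0$. The field $v$ remains a gradient, because its curl solves a linear homogeneous transport equation. As long as $\cN\le t^{-1/4}$, Lemma \ref{lem:en} and Gronwall's lemma give
\begin{equation}\label{eq:N}
\cN(t)\le C\eps^2\int_t^T(\tau/t)^{C_*}\tau^{-C_*-3}\,d\tau\le C\eps^2t^{-2}.
\end{equation}
For small $\eps$ this improves on the hypothesis. So the solution exists on $[1,T]$ and satisfies \eqref{eq:N}, uniformly in $T$. By the theorems of Rellich and Ascoli, a subsequence converges as $T\to\infty$ to a solution of \eqref{eq:dif} on $[1,\infty)$. The limit satisfies \eqref{eq:N} and \eqref{eq:interp}. It is radial if $(A,V)$ is.

By \eqref{eq:E3} and \eqref{eq:N}, the gradient field $v(1)-\nabla\phi_0(1)$ is $O(\eps^2)$ in $H^1$. Hence $v(1)$ has a potential $\phi(1)$ with
\[
\|\phi(1)-\phi_0(1)\|_{L^\infty}\le C\eps^2.
\]
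Define $\phi(t)$ by integrating the second equation of \eqref{eq:Gre} in time. Then $\nabla\phi=v$, and $u^\eps=ae^{i\phi/\eps}$ solves \eqref{eq:SP}. By \eqref{eq:coef} and \eqref{eq:interp}, $u^\eps$ is locally bounded in time with values in $\Sigma^n$. It is therefore continuous with values in $\Sigma^s$.

\subsection{The approximation}
By \eqref{eq:E3}, $\log(A/a_0)$ and its derivatives are $O(\eps^2t^{-3/5})$. By \eqref{eq:E2} and the conservation of mass, $a_0$ is bounded in $H^s$. Together with \eqref{eq:N} and \eqref{eq:E1}, this gives
\begin{equation}\label{eq:amp}
\|a-a_0\|_{H^s}+t\|a-a_0\|_{L^\infty}\le C\eps^2t^{-3/5}.
\end{equation}
This implies \eqref{eq:WKB2}.

It remains to compare the phases. The difference $\Phi=\phi-\phi_0$ solves
\[
\partial_t\Phi+\tfrac12(v+\nabla\phi_0)\cdot\nabla\Phi=\eps^2Q-W[|a|^2-a_0^2].
\]
By \eqref{eq:E2}, $|Q|\le Ct^{-6/5}$. By \eqref{eq:amp} and the inequality
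\[
\|W[f]\|_{L^\infty}\le C\|f\|_{L^1}^{2/3}\|f\|_{L^\infty}^{1/3},
\]
the last term is $O(\eps^2t^{-3/5-2/3})$. Both bounds are integrable in time. Integrating along characteristics, we get $\|\Phi(t)\|_{L^\infty}\le C\eps^2$ for all $t\ge1$. By \eqref{eq:E3} and \eqref{eq:N}, $\nabla\Phi=V-\nabla\phi_0+w$ is $O(\eps^2)$ in $W^{s,\infty}$, uniformly in time. Finally,
\[
e^{-i\phi_0/\eps}u^\eps-a_0=(a-a_0)e^{i\Phi/\eps}+a_0(e^{i\Phi/\eps}-1),
\]
and \eqref{eq:WKB1} follows. \qed

\end{document}
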